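\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\supp}{\operatorname{supp}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Mixed norm estimates for the adjoint restriction operator]{Sharp $L^p$-Sobolev estimates for the adjoint restriction operator in mixed norms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B10, 42B25}
\keywords{Restriction estimate, Strichartz estimate, Furstenberg set}

\begin{abstract}
Cho, Guo and Lee found the optimal $H^s$-$L^q_tL^r_x$ estimates for the adjoint restriction operator. We determine the optimal $W^{s,p}$-$L^q_tL^r_x$ estimates, endpoints included. The answer is complete for plane curves. With the recent restriction theorem for the sphere as an input, it is also complete for spheres and paraboloids, apart from one segment of exponents in $\R^{2+1}$. The main new ingredient is the sharp $L^3$ extension estimate with respect to one-dimensional measures in the plane.
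\end{abstract}

\maketitle

\section{Introduction}

Let $\phi$ be a smooth real function and let $0\neq a\in C_c^\infty(\R^d)$. We assume throughout that the Hessian $H\phi$ is nonsingular on $\supp a$. The associated extension operator is
\[Ef(x,t)=\int e^{i(x\cdot\xi+t\phi(\xi))}a(\xi)f(\xi)\,d\xi,\qquad (x,t)\in\R^d\times\R,\]
and the restriction conjecture predicts that
\begin{equation}\label{res}
\|Ef\|_{L^q(\R^{d+1})}\le C\|f\|_p,\qquad q>\frac{2(d+1)}d,\quad \frac{d+2}q=\frac d{p'}.
\end{equation}
For $d=1$ this is classical \cite{Zy,Ho}. For the sphere in higher dimensions, the estimates off the scaling line were recently obtained by OpenAI \cite{OA1,OA2}, and Chung \cite[Theorem 1.1]{Ch} deduced \eqref{res}. Since \eqref{res} is scale invariant, it follows for the paraboloid too. For indefinite Hessians the conjecture is open; see \cite{GLX} for $d=2$.

We say that $\phi$ \emph{satisfies} (R) if $H\phi$ is definite on $\supp a$ and \eqref{res} holds with $a$ replaced by the characteristic function of a neighborhood of $\supp a$. Thus (R) always holds when $d=1$, and by the works just quoted it holds for spheres and paraboloids in every dimension.

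Cho, Guo and Lee \cite[Theorem 1.2]{CGL} studied mixed norms in the range
\begin{equation}\label{range}
2\le q,r<\infty,\qquad \frac dr+\frac1q<\frac d2<\frac dr+\frac2q,
\end{equation}
where the Strichartz estimates fail but $E1\in L^q_tL^r_x$. They proved that $E$ maps $H^{s_c}$ to $L^q_tL^r_x$, where $s_c=d/r+2/q-d/2$, and that $s_c$ cannot be lowered. Define $p_c$ by
\[\frac dr+\frac2q=\frac d{p_c'}.\]
The last two inequalities in \eqref{range} say that $2<p_c<r$, and $H^{s_c}\subset L^{p_c}$. When $q=r$ their theorem therefore follows from \eqref{res}. Our first result decides when derivatives can be dispensed with in mixed norms.

\begin{thm}\label{leb}
Assume \eqref{range} and \textup{(R)}. If $d=2$, assume also $p_c\neq q$. Then
\begin{equation}\label{lp}
\|Ef\|_{L^q_tL^r_x}\le C\|f\|_{p_c}
\end{equation}
holds if and only if $p_c\le q$. If $p_c>q$, then $E$ is not even bounded from $L^\infty$ to $L^q_tL^r_x$.
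\end{thm}

For $d=1$ the classical range is $q\ge4$ (see \cite{Gr,HT}), whereas Theorem \ref{leb} reaches every $q>3$. For $d\ge2$ the case $p_c<q$ is only an interpolation of \eqref{res} with the Strichartz estimates, and the new point is the endpoint $p_c=q$.

\subsection*{\it Sobolev generalization}
Let $W^{s,p}$ be the Bessel potential space. We consider
\begin{equation}\label{sob}
\|Ef\|_{L^q_tL^r_x}\le C\|f\|_{W^{s,p}}.
\end{equation}
Two indices govern this estimate:
\[s_p=\frac dr+\frac2q-\frac d{p'},\qquad s_*=\frac1{d+1}\Big(\frac dr+\frac{d+2}q-d\Big).\]
Note that $s_2=s_c$, that $s_*\le s_c/(d+1)$, and that $s_*\le0$ exactly when $p_c\le q$.

\begin{thm}\label{main}
Assume \eqref{range}, and let $1<p<\infty$, $s\in\R$. The following conditions are necessary for \eqref{sob}:
\begin{equation}\label{cond}
s\ge\max(0,s_p,s_*),\qquad s>s_*\ \text{ if }s>0,\qquad s>s_p\ \text{ if }s>0\text{ and }p>q.
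\end{equation}
They are sufficient in each of the following cases:
\begin{enumerate}
\item[(i)] $\phi$ satisfies \textup{(R)}, and we exclude $s=s_*=0$ when $d=2$;
\item[(ii)] $H\phi$ has arbitrary signature and $s>s_c/2$.
\end{enumerate}
\end{thm}

The strong type estimate of \cite{CGL} is the case $p=2$ of (ii). Part (ii) and all our results for $d=1$ are independent of the recent preprints \cite{OA1,OA2,Ch}. We leave two cases undecided. One is the segment $p_c=q$, $s=0$ for $d=2$. The other is $s\le s_c/2$ without (R), which contains the restriction conjecture for indefinite Hessians.

We now check that \eqref{cond} is necessary. Modulating $f$ translates $Ef$, so $s\ge0$. Take $N^{-1}$-separated points $\xi_1,\dots,\xi_M$ in a cube where $|a|\gtrsim1$, a bump function $\psi\ge0$ of small support, and set
\[g(\xi)=\sum_{l=1}^M\pm\, e^{-ilN^2(\phi(\xi)-\nabla\phi(\xi_l)\cdot\xi)}\psi(N(\xi-\xi_l)).\]
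The extension of the $l$-th term has modulus $\gtrsim N^{-d}$ where $|t-lN^2|\le cN^2$ and $|x+t\nabla\phi(\xi_l)|\le cN$. These time intervals are disjoint. Averaging over the signs, we find a choice with
\begin{equation}\label{ex}
\|g\|_{W^{s,p}}\lesssim (MN)^s(MN^{-d})^{1/p},\qquad
\|Eg\|_{L^q_tL^r_x}\gtrsim N^{\frac dr+\frac2q-d}M^{1/q}.
\end{equation}
Taking $M=1$ gives $s\ge s_p$. Taking $M\sim N^d$ gives $s\ge s_*$, and also the last assertion of Theorem \ref{leb}.

For $s>0$, construct such functions $g_1,\dots,g_K$ in $K$ separated cubes of volume $\sim1/K$. Let $N_k$ increase so fast that all the time intervals are disjoint, and choose all signs together. The kernel of $(1-\Delta)^{s/2}$ is integrable away from the origin. Hence, as $N_1\to\infty$, the $p$-th powers of the Sobolev norms add up to $o(1)$ in the following sums.
\begin{itemize}
\item If $s=s_p$, take $M_k=1$ and $f=\sum N_k^{d/p-s}g_k$. Then $\|f\|_{W^{s,p}}\lesssim K^{1/p}$ and $\|Ef\|_{L^q_tL^r_x}\gtrsim K^{1/q}$, so $p\le q$.
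\item If $s=s_*$, take $M_k\sim N_k^d/K$ and $f=\sum(M_kN_k)^{-s}g_k$. Then $\|f\|_{W^{s,p}}\lesssim1$ and $\|Ef\|_{L^q_tL^r_x}\gtrsim K^s$, so \eqref{sob} fails.
\end{itemize}

\subsection*{\it A weighted estimate in the plane}
The case $d=1$ rests on the following theorem.

\begin{thm}\label{plane}
Let $d=1$, and let $\nu$ be a measure on $\R^2$ with $\nu(B(z,\rho))\le\rho$ for all $z$ and all $\rho\ge1$. Then, for $R\ge1$ and $\epsilon>0$,
\[\|Ef\|_{L^3(B(0,R),\,d\nu)}\le C_\epsilon R^\epsilon\|f\|_3.\]
In particular, $\|Ef\|_{L^3_tL^\infty_x(B(0,R))}\le C_\epsilon R^\epsilon\|f\|_3$.
\end{thm}

By \eqref{ex} with $r=\infty$ and $M\sim N$, the exponent $3$ on the left cannot be lowered, even for bounded $f$. The $TT^*$ method gives the exponent $4$. Wu \cite{Wu} reached $18/5$ through a weighted broad $L^2$ estimate. The recent improvement of that estimate by Zhao and Zhao \cite{ZZ} corresponds to $31/9$.

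Our only deep input for Theorem \ref{plane} is the two-ends Furstenberg inequality of Wang and Wu \cite{WW1,WW2}, which builds on Ren and Wang \cite{RW}. Its use in restriction theory goes back to \cite{WW1,Wu}. We apply it at all scales at once, after encoding a hypothetical counterexample by Lipschitz functions. Such branching functions for point-line pairs were used by Cohen, Pohoata and Zakharov \cite{CPZ}. The term capacity, and the suggestion of propagating such a quantity, come from \cite{OA1}.

\subsubsection*{Application to Strichartz estimates}
For the paraboloid we obtain the range of the Strichartz estimates with Fourier--Lebesgue data.

\begin{cor}\label{str}
Let $2<p<\infty$ and $2\le q,r<\infty$, with $p\ne q$ if $d=2$. Then
\[\|e^{it\Delta}\varphi\|_{L^q_t(\R,L^r_x(\R^d))}\le C\|\widehat\varphi\|_p\]
holds if and only if $d/r+2/q=d/p'$, $p\le q$ and $p<r$.
\end{cor}

We write $z=(x,t)$ and $f_\tau=f\chi_\tau$. Section 2 collects the tools. Theorem \ref{plane} is proved in section 3 and Theorem \ref{leb} in section 4. Section 5 contains the proofs of Theorem \ref{main} and Corollary \ref{str}.

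\section{Preliminaries}

\subsection*{\it Parabolic rescaling}
In sections 3 and 4 the Hessian is definite and the data lie in Lebesgue spaces. We absorb $a$ into $f$, decompose into small pieces, and change variables affinely, preserving the hyperplanes $t=\mathrm{const}$. So we may assume that
\[Ef(z)=\int_{[0,1)^d}e^{iz\cdot\Phi(\xi)}f(\xi)\,d\xi,\qquad \Phi(\xi)=(\xi,\phi(\xi)),\]
where $\phi$ and many of its derivatives are close to those of $|\xi|^2/2$ on a large cube. If $\tau$ is a cube with side $\delta$ and corner $\xi_\tau$, the coordinates
\begin{equation}\label{resc}
\delta^{-1}(\xi-\xi_\tau),\qquad \big(\delta(x+t\nabla\phi(\xi_\tau)),\ \delta^2t\big)
\end{equation}
lead to a phase of the same kind. The constant in \eqref{res} is unchanged.

\subsection*{\it Incidences}
We identify the line $\{x+t\omega=y\}$ with the point $(y,\omega)$. Points and lines range over fixed bounded sets, and their roles can be interchanged.

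\begin{lem}[Wang--Wu]\label{ww}
Let $0<\epsilon_2<\epsilon_1<1$ and $\Gamma\ge1$. Let $\mathcal L$ be a $\delta$-separated set of lines with at most $\Gamma\rho/\delta$ elements in each ball of radius $\rho\ge\delta$. For $\ell\in\mathcal L$ let $Y(\ell)$ be a set of at least $\kappa$ points, $\delta$-separated and within $O(\delta)$ of $\ell$. Suppose that each ball of radius $\delta^{\epsilon_1}$ contains at most $\delta^{\epsilon_2}\#Y(\ell)$ of them. Then $\bigcup Y(\ell)$ has a $\delta$-separated subset of cardinality
\[\gtrsim_{\epsilon_1,\epsilon_2}\ \delta^{\epsilon_1+1/2}\kappa^{3/2}\,\Gamma^{-1}\#\mathcal L.\]
\end{lem}

For $\Gamma=O(1)$ this is \cite[Theorem 2.1]{WW1}, in the form of \cite[Theorem 1.5]{WW2} with $t=1$. In general, apply that case to a maximal subset $\mathcal L'$ with at most $C\rho/\delta$ elements in each dyadic square of side $\rho\ge\delta$. The discarded lines are covered by disjoint saturated squares, so $\#\mathcal L\lesssim\Gamma\#\mathcal L'$.

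\subsection*{\it Two counting lemmas}

\begin{lem}\label{unif}
Given $l$ maps on a set $\Omega$ with $\#\Omega\le R^3$, there is $\Omega'\subset\Omega$ with $\#\Omega'\ge(\log R)^{-C_l}\#\Omega$ on which the nonempty fibers of each map have equal size up to a factor $(\log R)^{C_l}$. Here $R$ is large.
\end{lem}

\begin{proof}
By pigeonholing, find a subset of proportion $c\ge(C\log R)^{-l}$ whose elements lie, for each $i$, in fibers of size $\sim d_i$ of the $i$-th map. It meets $O(\#\Omega/d_i)$ such fibers. Repeatedly delete any fiber with fewer than $cd_i/(Cl)$ remaining elements. At least half of the subset survives.
\end{proof}

The next lemma is Tao's sparse decomposition \cite{Ta}.

\begin{lem}\label{sparse}
Let $D\ge2$, $\eta>0$, $L\ge10$ and $\rho_i=L^{(2D)^i}$. A set $X\subset\R^{d+1}$ of at most $L^7$ points is a union of $O_\eta(L^\eta)$ sets, each of which consists, for some $i\le7/\eta$, of clusters of diameter at most $4\rho_i$ at mutual distance at least $\rho_i^D$.
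\end{lem}

\begin{proof}
Give $z\in X$ the first index $i\ge0$ with $\#(X\cap B(z,\rho_{i+1}))\le L^{\eta(i+1)}$. Then $\#(X\cap B(z,\rho_i))\ge L^{\eta i}$. Cluster the points of index $i$ around a maximal $2\rho_i$-separated subset. At most $L^\eta$ centers lie within $\rho_{i+1}/2$ of a given one. So $O(L^\eta)$ colors suffice to give such neighbors different colors.
\end{proof}

\section{Proof of Theorem \ref{plane}}

In this section $d=1$. We use only that $|\phi'|\lesssim1$ and $|\phi''|\sim1$ on $[0,1]$, and the letter $s$ denotes a scale. A \emph{$\rho$-tube} is a translate of $\{|x+t\phi'(\xi)|\le\rho,\ |t|\le\rho^2\}$ for some $\xi\in[0,1]$. We prove a refinement of the theorem, which is needed in section 4.

\begin{prop}\label{key}
Let $X\subset\Z^2\cap[0,R)^2$, $n,\Theta\ge1$ and $\lambda>0$. Suppose that $\sup_{z+[0,1)^2}|Ef|\ge\lambda$ for all $z\in X$. Suppose also that $X$ has at most $n\rho$ points in each ball of radius $\rho\ge1$, and at most $\Theta\rho^2$ points in each $\rho$-tube with $1\le\rho\le\|f\|_\infty/\lambda$. Then
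\[\lambda^3\,\#X\le C_\epsilon R^\epsilon n^{3/4}\Theta^{1/4}\|f\|_3^3.\]
\end{prop}

The tube condition always holds with $\Theta=Cn$. To deduce Theorem \ref{plane}, let $\|f\|_3=1$ and sort the unit squares $Q$ according to $\nu(Q)\sim1/n$ and $\sup_Q|Ef|\sim\lambda$. Those with $n>R^2$ or $\lambda<1/R$ contribute $O(1)$ to $\int|Ef|^3d\nu$. Each of the remaining $O(\log^2R)$ classes contributes $O(R^\epsilon)$.

\medskip

Suppose that Proposition \ref{key} is false. We may take $\|f\|_3=1$, $R^{-1}\le\lambda\le1$ and $n,\Theta\le R^2$. For some $\epsilon>0$ and every integer $N$ there is then an example with
\begin{equation}\label{false}
\lambda^3\#X\ge R^\epsilon n^{3/4}\Theta^{1/4},\qquad R=K^{2N},
\end{equation}
where $K$ is an integer as large as we please. Constants may now depend on $N$, and $A\lessapprox B$ means $A\le C_N(\log R)^{C_N}B$. We choose $K$ so large that each such factor below is at most $R^{1/N^2}$. Later we let $N\to\infty$.

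\subsubsection*{Local orthogonality}
Let $\theta\subset[0,1)$ be a $K$-adic interval of length $K^{-i}$, $0\le i\le N$, with left endpoint $\xi_\theta$. Set
\[|z|_\theta=|\theta|\,|x+t\phi'(\xi_\theta)|+|\theta|^2|t|,\qquad
\cM_\theta F(z)=\sup_{z'}\frac{|F(z')|}{(1+|z-z'|_\theta)^{2(N-i+1)}},\]
and $F^*_\theta=\cM_\theta(Ef_\theta)$. If $\theta'$ is one of the $K$ children of $\theta$, then $|z|_{\theta'}\lesssim|z|_\theta$, so $\cM_\theta\lesssim\cM_{\theta'}$.

\begin{lem}\label{orth}
Let $Z$ have $O(1)$ points in each unit ball of $|\cdot|_\theta$.

\textup{(a)} Suppose $i<N$ and $Z\subset z_0+\{|x+t\phi'(\xi_\theta)|\lesssim K^{i+1},\ |t|\lesssim K^{2i}\}$. For any set $\cA$ of children of $\theta$,
\[\sum_{z\in Z}\cM_\theta\Big(\sum_{\theta'\in\cA}Ef_{\theta'}\Big)(z)^2\lesssim K\sum_{\theta'\in\cA}F^*_{\theta'}(z_0)^2.\]

\textup{(b)} If $i=N$ and $Z\subset\{|t|\le R\}$, then $\sum_{z\in Z}F_\theta^*(z)^2\lesssim R^{-1/2}\|f_\theta\|_2^2$.
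\end{lem}

\begin{proof}
Let $l=4(N-i+1)$. For $g$ supported in $\theta$, the Fourier support of $Eg$ lies in a box dual to the unit ball of $|\cdot|_\theta$. Hence
\[\cM_\theta(Eg)(z)^2\lesssim|\theta|^3\int|Eg(z')|^2(1+|z-z'|_\theta)^{-l}dz'.\]
In case (b) the weights add up to $O((1+|t'|/R)^{-3})$, and we use Plancherel's theorem in $x$.

In case (a), let $(y,\sigma)$ be the coordinates \eqref{resc} of $z'-z_0$, and put $V=1+|y|/K+|\sigma|$. The weights add up to $O(V^{1-l})$. For fixed $\sigma$, the function $V^{1-l}$ is comparable to its convolution with a positive bump whose $y$-frequencies are $O(1/K)$. The $Ef_{\theta'}$ have $y$-frequencies in disjoint intervals of length $1/K$, so they are almost orthogonal for this weight. Finally, $|Ef_{\theta'}(z')|^2\lesssim F^*_{\theta'}(z_0)^2V^{l-4}$ and $\iint V^{-3}dy\,d\sigma\sim K$.
\end{proof}

\subsubsection*{Selection of wave packets}
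For $(z,\xi)\in X\times[0,1)$, let $t_s$ be $t$ rounded down to a multiple of $R^s$, and let $\xi_u$ be $\xi$ rounded down to a multiple of $R^{-u}$. Here $s\in[0,1]$ and $u\in[0,\frac12]$ are first rounded to multiples of $1/(2N)$. Define
\[Q_{s,u}=\Big(t_s,\ \xi_u,\ \big\lfloor R^{u-s}\big(x+(t-t_s)\phi'(\xi_u)\big)\big\rfloor\Big).\]
This specifies a direction and an $R^{s-u}\times R^s$ box in that direction containing $z$. It locates the ray through $z$ with velocity $-\phi'(\xi)$, at time $t_s$, to within $O(R^{s-u})$. Following the ray to time $t_{s'}$, we see that
\begin{equation}\label{det}
(Q_{s,u},t_{s'},\xi_{u'})\ \text{ leaves }\ O\big(1+R^{(s-u)-(s'-u')}\big)\ \text{ values for }Q_{s',u'}.
\end{equation}
Let $\theta_i$ be the $K$-adic interval of length $K^{-i}$ containing $\xi$, and put
\[T_i=Q_{\frac iN,\frac i{2N}},\qquad B_i=\big(Q_{\frac iN+\frac1{2N},\frac i{2N}},\,t_{i/N}\big).\]
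These depend only on $(z,\theta_i)$. They describe boxes of sizes $K^i\times K^{2i}$ and $K^{i+1}\times K^{2i}$.

We construct numbers $A_i$ and sets $\Omega_i$ of pairs $(z,\theta)$, with $|\theta|=K^{-i}$ and $F^*_\theta(z)\gtrsim A_i$. Start with $\Omega_0=X\times\{[0,1)\}$ and $A_0=\lambda$.

Given $\Omega_i$, fix a point $z_B$ in each box $B$ which is a value of $B_i$. For $z\in B$ and each child $\theta'$ of $\theta$ we have $F^*_{\theta'}(z)\sim F^*_{\theta'}(z_B)$. The children with $F^*_{\theta'}(z_B)\le cA_i/K$ contribute less than half of $F^*_\theta(z)$. Sort the others into $O(\log R)$ classes by the dyadic size $A$ of $F^*_{\theta'}(z_B)$. For each $(z,\theta)\in\Omega_i$, one class $\cA$ satisfies
\[\cM_\theta\Big(\sum_{\theta'\in\cA}Ef_{\theta'}\Big)(z)\gtrapprox A_i.\]
Pass to $\Omega_i'\subset\Omega_i$, with $\#\Omega_i'\gtrapprox\#\Omega_i$, on which $A$ is constant and $\#\cA\sim m_i$ for some $m_i\in[1,K]$. On $\Omega_i'$ the class $\cA$ depends only on $B_i$. Let $\Omega_{i+1}$ consist of all $(z,\theta')$ with $(z,\theta)\in\Omega_i'$ and $\theta'\in\cA$, and put $A_{i+1}=\min(A,A_i)$.

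The triangle inequality gives
\begin{equation}\label{tri}
A_{i+1}\le A_i\lessapprox m_iA_{i+1}.
\end{equation}
By Lemma \ref{orth}(a), or trivially if $A_{i+1}=A_i$, on $\Omega_i'$
\begin{equation}\label{bes}
\text{each value of $B_i$ leaves }\lessapprox Km_i(A_{i+1}/A_i)^2\text{ values for }T_i.
\end{equation}

\subsubsection*{Passage to the limit}
Identify $(z,\theta)\in\Omega_N$ with $(z,\xi_\theta)$. Apply Lemma \ref{unif} to all tuples formed from the variables $Q_{s,u},t_s,\xi_u$; note that $Q_{0,0}$ is equivalent to $z$. We get $\Omega\subset\Omega_N$ with
\begin{equation}\label{size}
\#\Omega\gtrapprox\#X\cdot m_0\cdots m_{N-1}.
\end{equation}
For such tuples put
\[h(Y)=\log_R\#Y(\Omega),\qquad h(Y|Z)=h(Y,Z)-h(Z).\]
On \emph{every} fiber of $Z$, the variable $Y$ takes $R^{h(Y|Z)+O(N^{-2})}$ values. In particular, up to such errors, $h(Y|Z)$ decreases when $Z$ is replaced by a variable that leaves $O(1)$ values for $Z$. Define
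\[G(s,u)=h(Q_{s,u}),\qquad w(\tfrac iN)=\log_R(K^iA_i^2),\]
\[m(\tfrac i{2N})=\sum_{j<i}\log_Rm_j,\qquad k(\tfrac iN)=\sum_{j<i}h(t_{j/N}\,|\,T_{j+1},\xi).\]
By \eqref{det} and \eqref{tri}, these functions and $h(Q_{s,u},t_{s'},\xi_{u'})$ are bounded and Lipschitz on their grids, uniformly in $N$. Along a subsequence they converge uniformly to Lipschitz functions, for which we keep the same names. We may also assume $\log_Rn\to\mathsf n$ and $\log_R\Theta\to\vartheta$.

The functions $k$ and $m$ are nondecreasing. The function $G$ is nonincreasing in $s$ and nondecreasing in $u$. We set
\[M(s)=w(s)+G(s,s/2),\]
the exponent of the total mass of the selected wave packets of length $R^s$.

\begin{lem}\label{limit}
For $0\le s'\le s\le1$, $u\le s/2$ and $u\le v\le1/2$,
\begin{gather}
h(\xi_v|Q_{s,u})\ge m(v)-m(u),\qquad h(t_{s'}|Q_{s,u})\ge k(s)-k(s'),\label{p1}\\
M(s')-M(s)\le k(s)-k(s'),\label{p2}\\
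w(s')-w(s)\le2\big(m(s/2)-m(s'/2)\big)-(s-s')/2,\label{p3}\\
G(s,0)\ge G(0,0)-s-\mathsf n,\label{p4}\\
3M(1)\le G(1,v)-v.\label{p5}
\end{gather}
Moreover, $G(0,0)=\lim\log_R\#X$.
\end{lem}

\begin{proof}
We argue before the limit and suppress the errors. By construction $h(\theta_{j+1}|B_j)\le\log_Rm_j$. Comparison with \eqref{size} forces $h(z)=\log_R\#X$ and $h(\theta_{j+1}|z,\theta_j)=\log_Rm_j$. Since $Q_{s,u}$ is a function of $(z,\xi_u)$, the first part of \eqref{p1} follows.

For the second part, write $h(t_{s'}|Q_{s,u})$ as the sum of $h(t_{j/N}|Q_{s,u},t_{(j+1)/N})$ over $s'\le j/N<s$. By \eqref{det}, $(T_{j+1},\xi)$ leaves $O(1)$ values for the conditioning variables.

Next, $(T_i,\theta_j)$ leaves $O(1)$ values for $B_j$ when $j\ge i$, and it is a function of $(z,\theta_j)$. Therefore
\[h(\xi|T_i)=\sum_{j\ge i}\log_Rm_j.\]
Also, $(T_{i+1},\xi,t_{i/N})$ leaves $O(1)$ values for $B_i$. So \eqref{bes} gives
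\[h(T_i,\xi)\le h(T_{i+1},\xi)+h(t_{i/N}|T_{i+1},\xi)+\log_Rm_i+w(\tfrac{i+1}N)-w(\tfrac iN).\]
The last two displays give \eqref{p2} for consecutive grid points, and we sum.

Inequality \eqref{p3} follows from \eqref{tri}, and \eqref{p4} from the ball condition on $X$.

Finally, let $\tau$ be a $K$-adic interval of length $R^{-v}$, and let $n_\tau$ be the number of values of $Q_{1,v}$ with direction $\tau$. Each carries $R^{G(1,1/2)-G(1,v)}$ values of $T_N$. By Lemma \ref{orth}(b) and H\"older's inequality,
\[n_\tau R^{M(1)-G(1,v)}\lessapprox\|f_\tau\|_2^2\le R^{-v/3}\|f_\tau\|_3^2.\]
Raise this to the power $3/2$ and sum, using $\sum n_\tau^{3/2}\ge\sum n_\tau=R^{G(1,v)}$. This gives \eqref{p5}.
\end{proof}

\subsubsection*{Incidence inequalities}
Let $S$ be the support of the measure $dk$.

\begin{lem}\label{inc}
Let $u,\eta\ge0$ and $u+\eta\le s/2$. Put $\bar k=h(t_{s-\eta}|Q_{s,u+\eta})$ and $\bar m=h(\xi_{u+\eta}|Q_{s-\eta,u})$. Then
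\begin{equation}\label{i0}
G(s-\eta,u)+\bar m=G(s,u+\eta)+\bar k.
\end{equation}
If $s\in S$, then
\begin{gather}
G(s-\eta,u)\ge\min_{0\le v\le\eta}\big(G(s,u+v)-v\big)+\tfrac12\eta+\tfrac32\bar k,\label{i1}\\
2\bar m\le G(s,u+\eta)-G(s,u).\label{i2}
\end{gather}
If $m(u+v)>m(u)$ for all $v>0$, then
\begin{equation}\label{i3}
G(s,u+\eta)\ge\min_{0\le v\le\eta}\big(G(s-v,u)-v\big)+\tfrac12\eta+\tfrac32\bar m.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{det}, each of $(Q_{s-\eta,u},\xi_{u+\eta})$ and $(Q_{s,u+\eta},t_{s-\eta})$ leaves $O(1)$ values for the other. This gives \eqref{i0}.

Let $\eta>0$ and $\delta=R^{-\eta}$. We omit factors $R^{o(1)}$. Fix a value of $Q_{s,u}$ and map its box affinely onto the unit square. An element $(z,\xi)$ of the fiber gives a point, and a line through it with $\omega=R^u(\phi'(\xi)-\phi'(\xi_u))$. Up to bounded ambiguity, $Q_{s-v,u}$ is this point at resolution $R^{-v}$. Since $|\phi''|\sim1$, likewise $Q_{s,u+v}$ is the line at resolution $R^{-v}$.

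At resolution $\delta$ we thus have $R^{G(s-\eta,u)-G(s,u)}$ points and $R^{G(s,u+\eta)-G(s,u)}$ lines. Each line carries $R^{\bar k}$ points, and each point lies on $R^{\bar m}$ lines. A ball of radius $R^{-v}$ contains at most $R^{G(s,u+\eta)-G(s,u+v)}$ lines. By \eqref{p1}, a ball of radius $R^{-v}$ contains at most the proportion $R^{k(s-v)-k(s)}$ of the points of a line.

Suppose first that $k(s-v)<k(s)$ for all $v>0$. Then Lemma \ref{ww} applies with any $\epsilon_1$ and with
\[\log_R\Gamma=\max_{0\le v\le\eta}\big(G(s,u+\eta)-G(s,u+v)-\eta+v\big).\]
Letting $N\to\infty$ and then $\epsilon_1\to0$ gives \eqref{i1}. Interchanging points and lines gives \eqref{i3} under its own hypothesis.

For \eqref{i2}, consider the lines through one point and fix a small $v>0$. On each line at least half of the points are at distance $\ge R^{-v}$ from that point. Any of these lies within $O(\delta)$ of only $O(R^v)$ of the lines. Letting $v\to0$, we get $G(s-\eta,u)-G(s,u)\ge\bar m+\bar k$. With \eqref{i0} this is \eqref{i2}.

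The scales $s$ just considered have full $dk$-measure, so they are dense in $S$. By continuity, \eqref{i1} and \eqref{i2} hold on all of $S$.
\end{proof}

\subsubsection*{Decay of the capacity}
The mass in a box $Q_{s,u}$ has exponent $W(s,u)=M(s)-G(s,u)$. We define the capacity
\[\cC(s)=\max_{0\le u\le s/2}\big(W(s,u)+u\big).\]
It is Lipschitz, $\cC(s)\ge w(s)+s/2$, and $\cC(0)=w(0)$.

\begin{lem}\label{cap}
If $s'\le s$ and $s\in S$, then
\[\cC(s')\le\cC(s)-\tfrac12(s-s')-\tfrac12\big(k(s)-k(s')\big).\]
\end{lem}

\begin{proof}
Let $s'\le s\in S$, $\eta=s-s'$ and $u\le s'/2$. If $u+\eta\le s/2$, then \eqref{i1}, \eqref{p1} and \eqref{p2} give
\begin{equation}\label{int}
W(s',u)+u\le\cC(s)-\tfrac12\eta-\tfrac12\big(k(s)-k(s')\big).
\end{equation}
Otherwise $v=s'-u$ satisfies $u\le v<s/2$. We use \eqref{i0} with $(2v,v-u)$ in place of $(s,\eta)$. Together with \eqref{p1} and \eqref{p2}, it gives
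\[W(s',u)\le w(2v)+h(\xi_v|Q_{s',u}).\]
Since $s'\le s-(v-u)$, inequality \eqref{i2} bounds the last term by $\frac12(W(s,u)-W(s,v))$. By \eqref{p1} and \eqref{i2} we also have $2(m(s/2)-m(v))\le G(s,s/2)-G(s,v)$. So \eqref{p3} gives $w(2v)\le W(s,v)+v-s/2$. Adding these bounds,
\[W(s',u)+u\le\tfrac12\big(W(s,u)+u\big)+\tfrac12\big(W(s,v)+v\big)-\tfrac12\eta.\]
The two cases together show that
\begin{equation}\label{weak}
\cC(s')\le\cC(s)-\tfrac12(s-s'),\qquad s'\le s\in S.
\end{equation}

On each component of $(s',s)\setminus S$ the function $k$ is constant, and the right endpoint lies in $S$. So \eqref{weak} gives the required increment there. It remains to show that
\begin{equation}\label{der}
\cC'(s_0)\ge\tfrac12(1+\kappa),\qquad\kappa=k'(s_0),
\end{equation}
for almost every $s_0\in S$. We may assume that $s_0$ is a limit of points of $S$ from the right. If $\kappa=0$, use \eqref{weak}. If the maximum defining $\cC(s_0)$ is attained at some $u<s_0/2$, use \eqref{int} with $s\downarrow s_0$ in $S$.

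There remains the case $\kappa>0$ and $\cC(s_0)=w(s_0)+u$, where $u=s_0/2$. Discarding a null set of $s_0$, we may assume three things: $\mu=m'(u)$ exists, $s_0$ is a Lebesgue point of $k'$, and $G$ is differentiable at $(s,u)$ for almost every $s>s_0$. By \eqref{p3} and $\cC(s)\ge w(s)+s/2$, we have $\cC'(s_0)\ge1-\mu$. This proves \eqref{der} if $2\mu+\kappa\le1$.

Suppose $2\mu+\kappa>1$. Consider those $s>s_0$ for which $G$ is differentiable at $(s,u)$, $k'(s)>0$ and $2\mu+k'(s)>1$. They lie in $S$ and have density one to the right of $s_0$. If $\partial_uG(s,u)\le1$ at such a point, then \eqref{i0} and \eqref{i1} give $2\bar m+\bar k\le\eta+o(\eta)$ as $\eta\to0$, contradicting \eqref{p1}. Hence $\partial_uG(s,u)>1$, and \eqref{i1} gives
\[-\partial_sG(s,u)\ge\tfrac12\big(1+3k'(s)\big).\]
Since $-\partial_sG\ge0$ almost everywhere, we obtain
\[G(s_0,u)-G(s_0+\eta,u)\ge\tfrac12(1+3\kappa)\eta-o(\eta).\]
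By \eqref{p2}, therefore,
\[\cC(s_0+\eta)\ge W(s_0+\eta,u)+u\ge\cC(s_0)+\tfrac12(1+\kappa)\eta-o(\eta).\qedhere\]
\end{proof}

The dimension condition \eqref{p4} enters through the next lemma.

\begin{lem}\label{mass}
Suppose that $m(u)>0$ for all $u>0$, and let $s^*\in S$. Then
\[2M(0)+\cC(0)\le2M(s^*)+\cC(s^*)+\tfrac32\mathsf n.\]
\end{lem}

\begin{proof}
Let $J=M(0)-M(s^*)$. By Lemma \ref{cap} and \eqref{p2}, $\cC(0)\le\cC(s^*)-\frac12s^*-\frac12J$. So it is enough to prove $J\le s^*/3+\mathsf n$. Let $s$ minimize $M(s)+s/3$ on $[0,s^*]$. We shall show that $M(0)\le M(s)+s/3+\mathsf n$, and we may assume $s>0$. By minimality and \eqref{p2},
\begin{equation}\label{fro}
k(s)-k(s')\ge(s-s')/3,\qquad0\le s'\le s.
\end{equation}
In particular $s\in S$. Let $u$ attain the maximum in $\cC(s)$, so that it minimizes $G(s,u)-u$.

Apply Lemma \ref{inc} with $(0,u)$ in place of $(u,\eta)$. Then \eqref{i0} and \eqref{i1} give $2\bar m+\bar k\le u$. By \eqref{p1} and \eqref{fro}, it follows that $m(u)\le u/3$. Also, \eqref{i3} and \eqref{p4} give
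\[G(s,u)\ge G(0,0)-s-\mathsf n+\tfrac12u+\tfrac32m(u).\]
On the other hand, by \eqref{p3}, Lemma \ref{cap} and \eqref{fro},
\[w(0)\le\cC(2u)+2m(u)-2u\le\cC(s)-\tfrac23(s-2u)+2m(u)-2u.\]
Substitute $w(0)=M(0)-G(0,0)$ and $\cC(s)=M(s)-G(s,u)+u$. We get
\[M(0)-M(s)\le\frac s3+\mathsf n+\frac{m(u)}2-\frac u6\le\frac s3+\mathsf n.\qedhere\]
\end{proof}

\subsubsection*{Proof of Proposition \ref{key}}
Let $s^*=\max(S\cup\{0\})$, and let $b$ be the largest number in $[0,s^*/2]$ with $m(b)=0$. Put
\[\beta=G(0,0)-G(2b,b)-2b.\]
By \eqref{p4} and the monotonicity of $G$, we have $\beta\le\mathsf n$ and
\[G(2b+s,b)\ge G(2b,b)-s-(\mathsf n-\beta).\]
Inequalities \eqref{p1}--\eqref{p3} and Lemma \ref{inc} are invariant under the shift $(s,u)\mapsto(s+2b,u+b)$. Hence Lemma \ref{mass} applies to the shifted functions, with $\mathsf n-\beta$ in place of $\mathsf n$. It gives
\[3w(2b)+2G(2b,b)\le\max_{b\le u\le s^*/2}\big(3M(s^*)-G(s^*,u)+u-b\big)+\tfrac32(\mathsf n-\beta).\]
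(If $s^*=2b$, this is trivially true.) Since $k$ is constant on $[s^*,1]$, we have $M(s^*)\le M(1)$. Also $G(s^*,u)\ge G(1,u)$. By \eqref{p5}, the maximum is thus at most $-b$. Finally, $w(0)\le w(2b)-b$ by \eqref{p3}. Altogether,
\begin{equation}\label{end}
\lim\log_R(\lambda^3\#X)=\tfrac32w(0)+G(0,0)\le\tfrac34\mathsf n+\tfrac14\beta.
\end{equation}

From \eqref{tri}, $m(b)=0$ and $A_i\lesssim K^{-i}\|f\|_\infty$, we get $R^b\le R^{o(1)}\|f\|_\infty/\lambda$. So the tube condition shows that a box $Q_{2b,b}$ contains at most $\Theta R^{2b+o(1)}$ points of $X$. This means $\beta\le\vartheta$, and \eqref{end} contradicts \eqref{false}. \qed

\section{Proof of Theorem \ref{leb}}

Necessity was shown in section 1. The Strichartz estimates \cite{KT} give \eqref{lp} on the line $p_c=2$. For $d\ge2$, interpolating them with \eqref{res} covers all pairs in \eqref{range} with $p_c<q$. For $d=1$ these pairs are covered by interpolating with the segment $p_c=q$. We therefore assume from now on that $d\ne2$ and $p_c=q$. Then
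\begin{equation}\label{line}
\frac qr=q-1-\frac2d,\qquad \max\Big(2,1+\frac2d\Big)<q<2+\frac2d .
\end{equation}

It suffices to prove, for all such pairs, that
\begin{equation}\label{rst}
\|Ef\|_{L^q_tL^r_x}\lesssim|U|^{1/q}\qquad\text{if }|f|\le\chi_U.
\end{equation}
Indeed, real interpolation along the segment \cite{LP} then gives boundedness from $L^q$ to $L^q_tL^{r,q}_x$, and $L^{r,q}\subset L^r$ because $q<r$.

\subsubsection*{Reduction to separated cubes}
Write $\tau\sim\tau'$ if $\tau,\tau'$ are dyadic cubes of the same side $2^{-j}$, with disjoint closures, lying in a common cube of side $8\cdot2^{-j}$. We call $j$ the level of the pair. As a pointwise substitute for the Whitney decomposition of \cite{TVV}, we use
\begin{equation}\label{pw}
|Ef(z)|\lesssim\sum_{j\ge3}\ \max_{\tau\sim\tau'\text{ of level }j}\min\big(|Ef_\tau(z)|,|Ef_{\tau'}(z)|\big).
\end{equation}

To see this, fix $z$ and start with a cube made of $8^d$ cubes of side $2^{-j}$, where $j=3$. In a direction in which the current box has more than four layers, remove the outer layer with the smaller contribution to $Ef(z)$. That contribution is at most $8^{d-1}$ times the $j$-th term of \eqref{pw}. After $4d$ removals we have a cube made of $8^d$ cubes of side $2^{-j-1}$, and we repeat. The contribution of the remaining box tends to zero.

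\subsubsection*{A single scale}
Call $(\alpha,\gamma)$, with $\gamma\le1$, \emph{admissible} if the following holds for every $\eta>0$, uniformly over pairs $\tau\sim\tau'$ rescaled by \eqref{resc} to unit size. Let $|f|\le1$. Let $X\subset\Z^{d+1}$ lie in a ball of radius $\rho\ge1$ and have at most $n$ points in each row $t=\mathrm{const}$. Suppose that $\min(|Ef_\tau|,|Ef_{\tau'}|)\ge\lambda$ somewhere in $z+[0,1)^{d+1}$ for each $z\in X$. Then
\begin{equation}\label{adm}
\#X\lesssim_\eta\rho^\eta\lambda^{-\alpha}n^{1-\gamma}\|f\|_2^2.
\end{equation}
The admissible pairs form a convex set.

\begin{lem}\label{slack}
There is an admissible pair with $\alpha<q$ and $\gamma>q/r$.
\end{lem}

\begin{proof}
Suppose that $\|Ef_\tau Ef_{\tau'}\|_{L_t^{\alpha/2}L_x^{\beta/2}}\lesssim\|f\|_\alpha^2$, where $2\le\alpha\le\beta$. The product has bounded Fourier support, so its suprema over unit cubes obey the same estimate. If the row $t$ has $n_t$ points, this gives $\lambda^\alpha\sum_tn_t^{\alpha/\beta}\lesssim\|f\|_2^2$. Hence $(\alpha,\alpha/\beta)$ is admissible. In particular, by (R), $(\alpha,1)$ is admissible for every $\alpha>2+2/d$.

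Let $d\ge3$. Candy \cite[Theorem 1.2]{Ca} proved the above bilinear estimate for elliptic phases, with $\|f\|_2^2$ on the right, when $2\le\alpha,\beta\le4$ and $2/\alpha+(d+1)/\beta<(d+1)/2$. Take $\beta=2(d+1)/(d-1)$ and let $\alpha\downarrow2$. The closure of the admissible set then contains the segment from $(2,1-\frac2{d+1})$ to $(2+\frac2d,1)$. By \eqref{line}, it passes strictly above $(q,q/r)$.

Let $d=1$. Proposition \ref{key} shows that $(3,0)$ is admissible. The point $(q,q/r)$ lies inside the segment from $(3,0)$ to $(4,1)$. So it suffices to show that $(\frac{19}6,\frac5{24})$, which lies above that segment, is admissible.

Put $\Theta=Cn^{1/6}\lambda^{-2/3}$ with $C$ large. As long as some $\varrho$-tube with direction from $\tau$ and $1\le\varrho\le1/\lambda$ contains more than $\Theta\varrho^2$ remaining points of $X$, remove these points as a block. Let $X_1$ be what is left. Starting again from $X$, define $X_2$ in the same way using $\tau'$.

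A $\varrho$-tube contains $O(\varrho^3)$ lattice points. So each block has $\varrho\gtrsim\Theta$ and contains $\gtrsim\Theta^3$ points, and there are $O(\Theta^{-3}\#X)$ blocks of the first kind. The blocks of the second kind meeting a given one lie in $O(\lambda^{-2})$ rows, so there are $O(n\lambda^{-2}\Theta^{-3})$ of them. By transversality, two blocks of different kinds share $O(\lambda^{-2})$ points. Thus
\[\#\big(X\setminus(X_1\cup X_2)\big)\lesssim n\lambda^{-4}\Theta^{-6}\#X,\]
and the left side is at most $\#X/2$ if $C$ is large. Applying Proposition \ref{key} to $X_1$ and $X_2$, we get
\[\#X\lesssim\rho^\eta\lambda^{-3}n^{3/4}\Theta^{1/4}\|f\|_3^3\lesssim\rho^\eta\lambda^{-19/6}n^{19/24}\|f\|_2^2.\qedhere\]
\end{proof}

This lemma is the only step of the endpoint argument that we lack for $d=2$.

\subsubsection*{Summation over scales}
Let $|f|\le\chi_U$. For a pair $\pi=(\tau,\tau')$ of level $j$, a \emph{tile} of $\pi$ is a unit lattice cube in the coordinates \eqref{resc}. It lies over a dyadic time interval of length $4^j$. For dyadic $\lambda\le1$, call it a $\lambda$-tile if the supremum on it of $2^{jd}\min(|Ef_\tau|,|Ef_{\tau'}|)$ lies in $(\lambda/2,\lambda]$. By the Stein--Tomas theorem, each pair has $O(\lambda^{-6})$ $\lambda$-tiles.

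For dyadic $n\ge1$, let $\cI_j(\lambda,n)$ be the set of intervals of length $4^j$ over which the total number of $\lambda$-tiles of level $j$ lies in $[n,2n)$. At a time in such an interval, these tiles contribute $O(\lambda n^{1/r}2^{-jd/r'})$ to the $L^r_x$ norm of \eqref{pw}. This bound is geometric in $j$, and $qd/r'=d+2$. Hence
\[\|Ef\|_{L^q_tL^r_x}\lesssim\sum_{\lambda,n}\lambda n^{1/r}\Big(\sum_j2^{-jd}\,\#\cI_j(\lambda,n)\Big)^{1/q}.\]
Let $X_\pi$ be the set of $\lambda$-tiles of $\pi$ over the intervals of $\cI_j(\lambda,n)$, and let $L=Cn/\lambda$, where $C$ is a large power of $2$. With $(\alpha,\gamma)$ from Lemma \ref{slack}, we claim that for every $\eta>0$
\begin{equation}\label{claim}
\sum_j2^{-jd}\sum_{\pi\text{ of level }j}\#X_\pi\lesssim L^{3\eta}\lambda^{-\alpha}n^{1-\gamma}|U|.
\end{equation}
The inner sum is at least $n\,\#\cI_j(\lambda,n)$. So \eqref{claim} implies \eqref{rst}, because $\sum_{\lambda,n}\lambda^{1-\alpha/q}n^{1/r-\gamma/q}L^{3\eta/q}$ converges for small $\eta$.

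To prove \eqref{claim}, apply Lemma \ref{sparse} to each $X_\pi$ in its rescaled coordinates, with a large integer $D=D(d)$. At the cost of a factor $O(L^\eta\log L)$, we may assume the following for one dyadic number $\rho\in[L,L^{C_\eta}]$.
\begin{itemize}
\item Each $X_\pi$ consists of clusters of diameter $O(\rho)$ at mutual distance at least $\rho^D$.
\item Distinct pairs of the same level have no cube in common.
\item Distinct levels $j,j'$ satisfy $2^{|j-j'|}\ge\rho^D$.
\end{itemize}

For a cluster $B$ of $X_\pi$, choose a point $z_B$ in one of its tiles. Divide $\tau\cup\tau'$ into dyadic cubes $\kappa$ of side $2^{-j}\rho^{-3}$, and put
\[e_{B,\kappa}=|\kappa|^{-1/2}e^{-iz_B\cdot\Phi}\chi_\kappa,\qquad f_B=\sum_\kappa\langle f,e_{B,\kappa}\rangle e_{B,\kappa}.\]
Then $|f_B|\le1$. For $z$ in a tile of $B$, the phase $(z-z_B)\cdot\Phi$ varies by $O(\rho^{-2})$ on each $\kappa$. So replacing $f$ by $f_B$ changes $Ef_\tau(z)$ and $Ef_{\tau'}(z)$ by at most $2^{-jd}\lambda/4$. By \eqref{adm}, with $\eta/C_\eta$ in place of $\eta$,
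\[2^{-jd}\#B\lesssim L^\eta\lambda^{-\alpha}n^{1-\gamma}\sum_\kappa|\langle f,e_{B,\kappa}\rangle|^2.\]
It remains to show that the Gram matrix of all the $e_{B,\kappa}$ has norm $O(1)$ on $\ell^2$.

Let $e=e_{B,\kappa}$ and $e'=e_{B',\kappa'}$ have levels $j\le j'$, with $\kappa'\subset\kappa$. Put $\Lambda=2^{(j'-j)d}$, and let $\Delta$ be the length of $z_B-z_{B'}$ in the rescaled coordinates of $B'$. Van der Corput's lemma in one variable gives
\[|\langle e,e'\rangle|\lesssim\Lambda^{-1/2}\rho^3(1+\Delta)^{-1/2}.\]
If $j=j'$, a row of the matrix has at most $\rho^7$ nonzero off-diagonal entries of that level, each $O(\rho^{3-D/2})$. So the diagonal blocks have norm $O(1)$.

Let $j<j'$. The support of $e'$ meets those of at most $\rho^7$ functions of level $j$, so $\sum_e|\langle e,e'\rangle|\lesssim\rho^{10}\Lambda^{-1/2}$. The support of $e$ meets those of at most $\rho^7\Lambda$ functions of level $j'$. Of these, only $O(n\rho^{3d})$ have $z_{B'}$ over any one dyadic time interval of length $4^{j'}$. Therefore
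\[\sum_{e'}|\langle e,e'\rangle|\lesssim\Lambda^{-1/2}\rho^{3d+4}\sum_{l\le\rho^7\Lambda}l^{-1/2}\lesssim\rho^{3d+8}.\]
By Schur's test, the block $(j,j')$ has norm $O(\rho^{2d+9}2^{-(j'-j)/4})$. Since the levels are separated, these norms sum to $O(1)$ in $j'$, and in $j$, if $D$ is large. This proves \eqref{claim}. \qed

\section{Sobolev and Strichartz estimates: Proofs of Theorem \ref{main} and Corollary \ref{str}}

We return to the operator of section 1, with $H\phi$ of any signature. As in \cite{CGL}, data of frequency $\lambda$ are treated by splitting time at $\lambda$ and $\lambda^2$.

\begin{prop}\label{besov}
Assume \eqref{range}. Let $q\le\tilde q<\infty$, $\tilde p\le p\le\min(\tilde q,r)$ and $d/r+2/\tilde q=d/\tilde p'$. Suppose that $E$ is bounded from $L^{\tilde p}$ to $L^{\tilde q}_tL^r_x$, and that $s_p>\beta:=1/q-1/\tilde q$. Then $E$ is bounded from the Besov space $B^{s_p}_{p,q}$ to $L^q_tL^r_x$.
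\end{prop}

\begin{proof}
Let $I_1=[-2,2]$, and $I_T=\{T<|t|\le2T\}$ for dyadic $T\ge2$. Let $\|f\|_p=1$ and $\supp\widehat f\subset B(0,\lambda)$, $\lambda\ge1$. By Young's inequality for sequences, it suffices to find $c>0$ with
\begin{equation}\label{dy}
\|Ef\|_{L^q_t(I_T,L^r_x)}\lesssim\lambda^{s_p}\min(T/\lambda^2,\lambda^2/T)^c.
\end{equation}
For $T\le\lambda$, H\"older's inequality gives the bound $\lambda^\beta$, which is enough.

Let $\lambda\le T\le\lambda^2$ and $\delta=\lambda/T$. Take a smooth partition of unity $\psi_\tau$ on $\supp a$, subordinate to cubes $\tau$ of side $\sim\delta$, and points $\xi_\tau\in\tau\cap\supp a$. For large $l$ put $f^*=\sum_{|\alpha|\le l}\lambda^{-|\alpha|}|\partial^\alpha f|$, so that $\|f^*\|_p\lesssim1$. Since $\delta\ge1/\lambda$, integration by parts gives, for $t\in I_T$,
\begin{equation}\label{ibp}
|E(\psi_\tau f)(x,t)|\lesssim\big(1+\lambda^{-1}|x+t\nabla\phi(\xi_\tau)|\big)^{-l}\int_\tau f^*.
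\end{equation}
Because $H\phi$ is nonsingular, each ball of radius $\lambda$ contains $O(1)$ of the points $t\nabla\phi(\xi_\tau)$.

Let $\mu=(\lambda^2/T)^\epsilon$. The balls $|x+t\nabla\phi(\xi_\tau)|\le\mu\lambda$ have overlap $O(\mu^d)$. We use $p\le\min(\tilde q,r)$ and $d/\tilde p-d/p=2\beta-s_p$. The parts of the $E(\psi_\tau f)$ inside these balls then contribute to \eqref{dy} at most a constant times
\[\mu^dT^\beta\Big(\sum_\tau\|E(\psi_\tau f)\|^p_{L^{\tilde q}_tL^r_x}\Big)^{1/p}\lesssim\mu^dT^\beta\delta^{2\beta-s_p}=\mu^d\lambda^{s_p}(T/\lambda^2)^{s_p-\beta}.\]
By \eqref{ibp}, the remaining parts contribute at most a constant times
\[\mu^{-l/2}T^{1/q}\lambda^{d/r}\delta^{d/p'}=\mu^{-l/2}\lambda^{s_p}(\lambda^2/T)^{d/p'-1/q}.\]
Taking $\epsilon$ small and then $l$ large gives \eqref{dy}.

For $T\ge\lambda^2$, use \eqref{ibp} with $T^{1/2}$ in place of $\lambda$. With Bernstein's inequality it gives
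\[\|Ef(\cdot,t)\|_r\lesssim T^{\frac dr-\frac d2}\|f\|_r\lesssim T^{\frac dr-\frac d2}\lambda^{\frac dp-\frac dr}.\]
This is \eqref{dy} with $c=d/2-d/r-1/q>0$.
\end{proof}

\subsubsection*{Proof of Theorem \ref{main}}
If $s=0$, then \eqref{cond} says that $p_c\le\min(p,q)$, and Theorem \ref{leb} applies. So let $s>0$. Put $\sigma=\max(0,s_*)$ in case (i) and $\sigma=s_c/2$ in case (ii). In both cases $\sigma<s$ and $s_*\le\sigma\le s_c/2$. We claim that, for all $1<p<\infty$,
\begin{equation}\label{bq}
E:B^{s_p}_{p,q}\to L^q_tL^r_x\quad\text{is bounded whenever }s_p>\sigma.
\end{equation}

By embedding we may assume $p\ge2$, so that $s_p\le s_c$. Put $\beta=\max(s_p/2,\sigma)$. Then $\beta<s_p$ and $s_p/2\le\beta\le s_c/2$. Define
\[\frac1{\tilde q}=\frac1q-\beta,\qquad\frac d{\tilde p}=\frac d2-s_c+2\beta.\]
We have $d/r+2/\tilde q=d/\tilde p'$ and $2\le\tilde p\le p<p_c<r$. Moreover,
\[d\Big(\frac1q-\frac1p\Big)=(d+1)s_*-s_p<ds_*\le d\beta,\]
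so $p<\tilde q$. If $\tilde p=2$, as is always true in case (ii), the hypothesis of Proposition \ref{besov} is a Strichartz estimate. Otherwise it follows from Theorem \ref{leb}, since $\tilde p<\tilde q$. This proves \eqref{bq}.

If $s=s_p$ and $p\le q$, then $W^{s,p}\subset B^s_{p,\max(p,2)}\subset B^s_{p,q}$, and we are done. If $s>s_p$, choose $p_1\in(1,p]$ with $\sigma<s_{p_1}<s$. Multiplication by a smooth cutoff maps $W^{s,p}$ into $B^{s_{p_1}}_{p_1,q}$, so \eqref{bq} applies again. \qed

\subsubsection*{Proof of Corollary \ref{str}}
Scaling forces $p=p_c$, and Gaussian data force $p<r$. Under these conditions \eqref{range} holds. By scaling and density, the estimate is then equivalent to \eqref{lp} for $\phi(\xi)=-|\xi|^2$, and we apply Theorem \ref{leb}. \qed

\end{document}
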